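\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\CA}{\mathcal{A}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal domains for high Steklov eigenvalues]{Optimal domains for high Steklov eigenvalues\\ converge to the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit shape of the domains that maximise the $k$-th Steklov eigenvalue as $k\to\infty$. Among all domains of unit volume in $\R^d$, $d\ge2$, the supremum of this eigenvalue is asymptotic to a constant multiple of $k^{1/(d-1)}$, and every asymptotically maximising sequence converges in measure to a ball. No convexity, topological restriction or uniform regularity is assumed. For $d\ge3$ we obtain an asymptotically sharp inequality between the eigenvalue, the volume and the boundary area, from which the ball is also the limit shape at prescribed boundary area. In a closed manifold, the limit shapes at prescribed volume are isoperimetric regions. The sharp constants are given by variational problems on a cube, and can differ from those in Weyl's law: the disc is the planar limit shape, but is not itself asymptotically optimal. The main step is to show that the Steklov counting function $\Gamma$-converges to a multiple of the perimeter.
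\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $d\ge2$ which is either Euclidean space, or closed and connected. By a \emph{domain} we mean a bounded open set $\Omega\subset M$, possibly disconnected, with smooth non-empty boundary. The Steklov problem on $\Omega$ is
\[
\begin{cases}
\Delta u=0&\text{in }\Omega,\\
\partial_\nu u=\sigma u&\text{on }\partial\Omega,
\end{cases}
\]
where $\nu$ is the outer unit normal. We list its eigenvalues with multiplicity,
\[
0=\sigma_0(\Omega)\le\sigma_1(\Omega)\le\sigma_2(\Omega)\le\dots\nearrow\infty,
\]
and write $N(\Omega,\lambda)=\#\{k\ge0:\sigma_k(\Omega)<\lambda\}$. On a fixed domain, Weyl's law reads
\begin{equation}\label{eq:weyl}
N(\Omega,\lambda)\sim w_d\,|\partial\Omega|\,\lambda^{d-1}\quad\text{as }\lambda\to\infty,\qquad w_d=\frac{\omega_{d-1}}{(2\pi)^{d-1}},
\end{equation}
where $\omega_j$ is the volume of the unit ball of $\R^j$. Background can be found in the surveys \cite{CGGS,GP}.

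Sharp upper bounds for \emph{every} eigenvalue are known only in special situations. Conformal invariance gives them for planar domains of prescribed perimeter \cite{GKL}. Separation of variables gives them for warped products, in the recent work of Brisson, Colbois, Girouard, Gittins and Lagac\'e-Taylor \cite{BCGGL}, whose bounds involve the volume and the boundary area. For general domains in $\R^d$, the sharp results concern the bottom of the spectrum. The ball maximises $\sigma_1$ at given volume \cite{Brock}, and also $\sigma_1\cdots\sigma_d$ \cite{ZTL}, but it does not maximise $\sigma_1$ at given boundary area \cite{FS}. For an arbitrary index $k\ge1$, Colbois, El Soufi and Girouard \cite{CEG} proved that
\begin{equation}\label{eq:CEG}
\sigma_k(\Omega)\,|\partial\Omega|\,|\Omega|^{\frac{2-d}{d}}\le C_d\,k^{2/d},
\end{equation}
and Vinokurov \cite{Vin} found the best constant for $k=1,2$ and $d\ge7$. At given volume, maximisers of $\sigma_k$ exist in a relaxed sense \cite{BBG}, and their shape is unknown for $k\ge2$. Planar computations \cite{AKO} suggest that they resemble discs with $k$ ripples.

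It is therefore natural to ask what happens as $k\to\infty$. For the Laplacian, the question whether optimal domains of given volume converge to a ball has been much studied since the work of Antunes and Freitas \cite{AF}. It is tied to P\'olya's conjecture \cite{CE}, and limit shapes have been found within restricted classes: rectangles and cuboids \cite{AF,GL}, or convex sets, for Riesz means \cite{FL}. For Dirichlet eigenvalues at given perimeter in the plane, optimal sets are convex and tend to a disc \cite{BF}. The common difficulty is that Weyl's law is not uniform in the domain. We solve the Steklov problem without restricting the class of domains.

\subsection{Main results}
Let $P_d=d\,\omega_d^{1/d}$ be the boundary area of a ball of unit volume. The Fraenkel asymmetry of $\Omega\subset\R^d$ is
\[
\CA(\Omega)=\min\bigl\{|\Omega\triangle B|/|\Omega| : B\text{ is a ball with }|B|=|\Omega|\bigr\}.
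\]

\begin{theorem}\label{thm:volume}
Let $d\ge2$. There are constants $\alpha_d,\kappa_d>0$ and a sequence $\eps_k\to0$ such that, for every domain $\Omega\subset\R^d$ and every $k\ge1$,
\begin{equation}\label{eq:volume}
\alpha_dP_d\,\bigl(1+\kappa_d\,\CA(\Omega)^2\bigr)\,\bigl(\sigma_k(\Omega)|\Omega|^{1/d}\bigr)^{d-1}\le(1+\eps_k)\,k.
\end{equation}
Moreover, there are connected domains $\Omega_k$ such that
\begin{equation}\label{eq:volumesharp}
\lim_{k\to\infty}\frac{\alpha_dP_d}{k}\bigl(\sigma_k(\Omega_k)|\Omega_k|^{1/d}\bigr)^{d-1}=1.
\end{equation}
\end{theorem}

Given functionals $F_k$, we call a sequence $(\Omega_k)$ \emph{asymptotically maximising} if $F_k(\Omega_k)/\sup F_k\to1$. Exact maximisers have this property whenever they exist. The following is an immediate consequence of Theorem~\ref{thm:volume}.

\begin{coro}\label{coro:ball}
For every $d\ge2$,
\[
\lim_{k\to\infty}k^{-\frac1{d-1}}\sup\{\sigma_k(\Omega):\Omega\subset\R^d,\ |\Omega|=1\}=(\alpha_dP_d)^{-\frac1{d-1}}.
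\]
After translations, every asymptotically maximising sequence satisfies $|\Omega_k\triangle B|\to0$, where $B$ is a ball of unit volume.
\end{coro}

The constant $\alpha_d$ is defined in \eqref{def:alpha} and satisfies $\alpha_d\le w_d$. Inserting the isoperimetric inequality in \eqref{eq:weyl} would predict Corollary~\ref{coro:ball} with $\alpha_d=w_d$. In the plane this prediction is wrong, and the optimal boundaries have to oscillate.

\begin{proposition}\label{prop:plane}
We have $\frac1{2\pi}\le\alpha_2\le\frac{15}{16\pi}<\frac1\pi=w_2$. Moreover, every asymptotically maximising sequence of planar domains of unit area satisfies $\liminf|\partial\Omega_k|>P_2$.
\end{proposition}

\subsection{Constraining the boundary area}
For $\Omega\subset\R^d$, consider the scale-invariant quantities
\[
X_k(\Omega)=\frac1k\bigl(\sigma_k(\Omega)|\Omega|^{1/d}\bigr)^{d-1},\qquad
Y_k(\Omega)=\frac1k\Bigl(\sigma_k(\Omega)|\partial\Omega||\Omega|^{\frac{2-d}d}\Bigr)^{d/2}.
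\]
They are bounded, by \eqref{eq:volume} and \eqref{eq:CEG}. For $d\ge3$, the sharp relation between them is asymptotically linear.

\begin{theorem}\label{thm:twoterm}
Let $d\ge3$. There is a constant $\beta_d>0$ with the following properties. If $k_m\to\infty$ and the domains $\Omega_m\subset\R^d$ satisfy $X_{k_m}(\Omega_m)\to x>0$, $Y_{k_m}(\Omega_m)\to y$ and $\CA(\Omega_m)\to A$, then
\begin{equation}\label{eq:twoterm}
\alpha_dP_d\,(1+\kappa_dA^2)\,x+\beta_d\,y\le1.
\end{equation}
Conversely, if $x>0$, $y\ge0$ and $\alpha_dP_dx+\beta_dy=1$, then there are connected domains $\Omega_k$ with $X_k(\Omega_k)\to x$ and $Y_k(\Omega_k)\to y$.
\end{theorem}

This settles the asymptotic problem for every normalisation that lies strictly between those of \eqref{eq:volume} and \eqref{eq:CEG}.

\begin{coro}\label{coro:theta}
Let $d\ge3$ and $0<\theta<1$, and put $p=\frac{1-\theta}{d-1}$, $q=\frac{2\theta}d$. Then
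\begin{multline*}
\lim_{k\to\infty}k^{-p-q}\sup_{\Omega\subset\R^d}\sigma_k(\Omega)\,|\partial\Omega|^\theta\,|\Omega|^{\frac{1-(d-1)\theta}{d}}\\
=\Bigl(\frac{p}{(p+q)\alpha_dP_d}\Bigr)^{p}\Bigl(\frac{q}{(p+q)\beta_d}\Bigr)^{q},
\end{multline*}
and $\CA(\Omega_k)\to0$ along every asymptotically maximising sequence. In particular, taking $\theta=\frac1{d-1}$, the limit shape at prescribed boundary area is a ball.
\end{coro}

\begin{rem}
No shape is selected at $\theta=1$. Indeed, the union $\Omega'$ of two distant copies of $\Omega$ satisfies $Y_{2k}(\Omega')=Y_k(\Omega)$.
\end{rem}

\begin{rem}
We characterise $\alpha_d$ and $\beta_d$ variationally, in \eqref{def:alpha} and \eqref{def:beta}, but we do not compute them in closed form. In particular, we leave open whether $\alpha_d<w_d$ for $d\ge3$.
\end{rem}

\subsection{Domains in a closed manifold}
The same constant $\alpha_d$ governs the problem in every closed manifold. Let $I_M(v)$ be the least perimeter of a subset of $M$ of volume $v$. The sets that attain it are called isoperimetric regions.

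\begin{theorem}\label{thm:manifold}
Let $M$ be closed and $0<v<|M|$. Then
\[
\lim_{k\to\infty}k^{-\frac1{d-1}}\sup\{\sigma_k(\Omega):\Omega\subset M,\ |\Omega|=v\}=\bigl(\alpha_dI_M(v)\bigr)^{-\frac1{d-1}}.
\]
Every asymptotically maximising sequence is precompact for convergence in measure, and its limit points are isoperimetric regions.
\end{theorem}

All these results rest on the following substitute for \eqref{eq:weyl}, in which the domain may vary with $\lambda$. We write $\Omega_m\to E$ for local $L^1$ convergence of the indicator functions.

\begin{theorem}\label{thm:gamma}
Let $\lambda_m\to\infty$.
\begin{enumerate}
\item If $\lambda_m^{1-d}N(\Omega_m,\lambda_m)$ is bounded, then a subsequence of $(\Omega_m)$ converges to a set of finite perimeter.
\item If $\Omega_m\to E$, then $\liminf\lambda_m^{1-d}N(\Omega_m,\lambda_m)\ge\alpha_d\Per(E)$.
\item If $E$ has finite volume and perimeter, then there are domains $\Omega_m\to E$ with $\lambda_m^{1-d}N(\Omega_m,\lambda_m)\to\alpha_d\Per(E)$.
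\end{enumerate}
\end{theorem}

\subsection{Ideas of the proofs and plan}
Maximising $\sigma_k$ amounts to minimising $N(\cdot,\lambda)$. We treat this integer as the energy of a phase transition whose interface has width $1/\lambda$. The general scheme, with its cell formula for the surface tension, is the classical one of $\Gamma$-convergence \cite{Mod,AB}. The obstacle is that $N$ is a Morse index rather than an integral. Cutting a rough domain, even along a set of small area, can create arbitrarily many low eigenvalues. We get around this by burying every cut inside a union of balls of radius comparable to $1/\lambda$. Each ball costs a bounded number of eigenvalues, and a density estimate shows that few balls are needed.

Section~\ref{sec:prelim} introduces the local counting function and the two constants. Section~\ref{sec:control} contains the proof of Theorem~\ref{thm:gamma}, together with the corresponding results for the eigenvalues produced by small holes in the interior. These live at a longer wavelength and account for the second term in \eqref{eq:twoterm}. The eigenvalue bounds are deduced in Section~\ref{sec:bounds}.

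\section{Preliminary material}\label{sec:prelim}

\subsection{Notation and conventions}
We write $|\cdot|$ for both volume and hypersurface area, and $\de A_S$ for the area measure on $S$. The letter $C$ denotes a constant depending only on $M$, unless further dependence is indicated. Throughout,
\[
Q=(-\tfrac12,\tfrac12)^d,\qquad H=\{x\in\R^d:x_d<0\}.
\]
For the perimeter $\Per(E;U)$ of $E$ in $U$ and its standard properties we refer to \cite{Maggi}.

Our constructions produce sets with corners. By mollifying its local graphs, a bounded Lipschitz open set can be approximated by smooth ones with the same number of components, uniform Lipschitz character, and converging volume and boundary area. Each Steklov eigenvalue then converges; see \cite{Bog}, whose argument is local and applies in $M$. We refer to this as \emph{smoothing}. It also shows that the suprema above are unchanged if Lipschitz sets are admitted.

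\subsection{Counting eigenvalues locally}
The index $\ind q$ of a quadratic form $q$ is the largest dimension of a subspace on which $q$ is negative definite. When it is finite, it is also the least codimension of a subspace on which $q\ge0$. Hence, for finitely many forms $q_j$ and linear maps $T_j$,
\begin{equation}\label{eq:sub}
q(u)\ge\sum_jq_j(T_ju)\ \text{ for all }u\qquad\Longrightarrow\qquad\ind q\le\sum_j\ind q_j.
\end{equation}

All our forms act on Lipschitz functions on $M$. For a bounded open set $D$ and a finite measure $\mu$ on $\overline D$, put
\[
n(D,\mu)=\ind\Bigl(u\mapsto\int_D|\nabla u|^2-\int u^2\de\mu\Bigr).
\]
By the min--max principle, $N(\Omega,\lambda)=n(\Omega,\lambda\de A_{\partial\Omega})$ is the index of
\[
q_{\Omega,\lambda}(u)=\int_\Omega|\nabla u|^2-\lambda\int_{\partial\Omega}u^2.
\]
Note that $\sigma_k(\Omega)\ge\lambda$ if and only if $N(\Omega,\lambda)\le k$.

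For $U$ open, let $N(\Omega,\lambda;U)$ be the index of $q_{\Omega,\lambda}$ on functions with compact support in $U$. It depends only on $\Omega\cap U$, and for disjoint open sets $U_j\subset U$,
\begin{equation}\label{eq:super}
\sum_jN(\Omega,\lambda;U_j)\le N(\Omega,\lambda;U)\le N(\Omega,\lambda).
\end{equation}
In $\R^d$ we have $N(t\Omega,\lambda/t;tU)=N(\Omega,\lambda;U)$. A $(1+\eta)$-bi-Lipschitz diffeomorphism $\Phi$ changes Rayleigh quotients by a factor of at most $(1+\eta)^{2d+1}$, so that
\begin{equation}\label{eq:bilip}
N\bigl(\Phi(\Omega),(1+\eta)^{-2d-1}\lambda;\Phi(U)\bigr)\le N(\Omega,\lambda;U).
\end{equation}
Finally, for $0\le\chi\le1$ and $0<\eta<1$ we often use
\begin{equation}\label{eq:cutoff}
|\nabla(\chi u)|^2\le(1+\eta)\chi^2|\nabla u|^2+2\eta^{-1}|\nabla\chi|^2u^2.
\end{equation}

\subsection{A local form of inequality \texorpdfstring{\eqref{eq:CEG}}{(1.2)}}
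The next lemma follows the proof in \cite{CEG}, with an additional cut-off.

\begin{lem}\label{lem:local}
\end{lem}
\begin{lemma}\label{lem:annuli}
Let $D\subset\R^d$ be bounded and open, let $\mu$ be a finite non-atomic measure on $\overline D$, and suppose that $k=n(D,\mu)+1$ is finite. If $\chi:\R^d\to[0,1]$ is Lipschitz and $v=|D\cap\{\chi>0\}|$, then
\[
\int\chi^2\de\mu\le Ck^{2/d}v^{\frac{d-2}d}+C\|\nabla\chi\|_\infty^2\,v.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{GNY}, there are $2k$ annuli $A_i=\{r_i\le|x-x_i|<R_i\}$, each carrying a fraction at least $(Ck)^{-1}$ of the measure $\chi^2\mu$, whose doubles $2A_i=\{r_i/2\le|x-x_i|<2R_i\}$ are disjoint. We keep $k$ of them for which $|2A_i\cap D\cap\{\chi>0\}|\le v/k$. The piecewise linear radial cut-offs $u_i$, equal to $1$ on $A_i$ and to $0$ outside $2A_i$, satisfy $\int|\nabla u_i|^d\le C$. The $k$ functions $\chi u_i$ are orthogonal for the form defining $n(D,\mu)$, so this form is non-negative on one of them. For that function, H\"older's inequality gives
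\[
\frac1{Ck}\int\chi^2\de\mu\le\int_D|\nabla(\chi u_i)|^2\le C\Bigl(\frac vk\Bigr)^{\frac{d-2}d}+2\|\nabla\chi\|_\infty^2\frac vk.\qedhere
\]
\end{proof}

\subsection{The two constants}
The first constant is the least number of eigenvalues per unit area of an interface that is flat on a large scale:
\begin{equation}\label{def:alpha}
\alpha_d=\sup_{\delta>0}\ \inf\bigl\{\lambda^{1-d}N(\Omega,\lambda;Q):\lambda\ge\delta^{-1},\ |(\Omega\triangle H)\cap Q|\le\delta\bigr\}.
\end{equation}
Here $\Omega\subset\R^d$ ranges over open sets that are smooth in a neighbourhood of $\overline Q$. For $\Omega=H$, we can compare with the cylinder $H\cap Q$, carrying the Steklov condition on its top face and the Neumann condition elsewhere. By separation of variables its eigenvalues are $\pi|j|\tanh(\pi|j|/2)$, $j\in\mathbb N_0^{d-1}$. Hence $\alpha_d\le w_d$. We prove that $\alpha_d>0$ at the end of Section~\ref{sec:corr}.

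For $d\ge3$, the second constant is
\begin{equation}\label{def:beta}
\beta_d=\inf\Bigl\{n(Q,\rho\de x)\Bigl(\int_Q\rho\Bigr)^{-d/2}:0<\rho\in C^\infty(\overline Q)\Bigr\}.
\end{equation}
It is positive by Lemma~\ref{lem:annuli} with $\chi=1$, since $n(Q,\rho\de x)\ge1$.

\begin{lemma}\label{lem:beta}
Let $d\ge3$, let $K$ be an open cube, and let $\mu$ be a measure with compact support in $K$ and bounded density with respect to the area measure of a smooth hypersurface. Then $n(K,\mu)\ge\beta_d\,\mu(K)^{d/2}|K|^{1-d/2}$.
\end{lemma}

\begin{proof}
We may assume that $\mu\ne0$ and, by scaling, that $K=Q$. Let $\rho_j$ be the mollification of $\mu$ at scale $1/j$, plus the constant $1/j$. By compactness of the trace operator and Poincar\'e's inequality, there are $\delta_j\to0$ such that
\[
\int_Qu^2\rho_j\le\int u^2\de\mu+\delta_j\Bigl(\int_Q|\nabla u|^2+\int u^2\de\mu\Bigr).
\]
Therefore $n\bigl(Q,(1+2\delta_j)^{-1}\rho_j\de x\bigr)\le n(Q,\mu)$. Now use \eqref{def:beta} and let $j\to\infty$.
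\end{proof}

\section{Control of the counting function}\label{sec:control}

\subsection{Compactness}
A bound on $\lambda^{1-d}N(\Omega,\lambda)$ does not bound $|\partial\Omega|$ when $d\ge3$. It does bound the perimeter that is visible at scale $1/\lambda$. The reason is the following dichotomy, which we prove by De Giorgi's iteration.

\begin{lemma}\label{lem:dichotomy}
There are $R_0\ge10d$ and $r_0>0$, with $r_0=\infty$ for $M=\R^d$, such that the following holds. If $R_0/\lambda\le r<r_0$ and $N(\Omega,\lambda;B(x,4r))=0$, then
\[
\text{either}\quad\Omega\cap B(x,r)=\varnothing\qquad\text{or}\quad|B(x,r)\setminus\Omega|\le\frac{C}{\lambda r}\,r^d.
\]
\end{lemma}

\begin{proof}
Write $B_t=B(x,t)$, and take $r_0$ so small that $B_{4r}$ is uniformly bi-Lipschitz to a Euclidean ball. By hypothesis,
\begin{equation}\label{eq:stable}
\lambda\int_{\partial\Omega}\chi^2\le\int_\Omega|\nabla\chi|^2
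\end{equation}
for every $\chi$ with compact support in $B_{4r}$. Thus $|\partial\Omega\cap B_{2r}|\le Cr^{d-2}/\lambda$, and the $L^1$ Poincar\'e inequality gives
\[
\min\{|\Omega\cap B_{2r}|,\,|B_{2r}\setminus\Omega|\}\le C(\lambda r)^{-1}r^d.
\]
It remains to treat the case where the minimum is $|\Omega\cap B_{2r}|$. Put $t_j=(1+2^{-j})r$ and $v_j=r^{-d}|\Omega\cap B_{t_j}|$. Let $\chi_j$ be a cut-off equal to $1$ on $B_{t_{j+1}}$ and to $0$ outside $B_{t_j}$, with $|\nabla\chi_j|\le2^{j+1}/r$. The Sobolev inequality for the $BV$ function $\chi_j^2\mathbf 1_\Omega$, together with \eqref{eq:stable}, yields
\[
r^{d-1}v_{j+1}^{\frac{d-1}d}\le C\int_{\partial\Omega}\chi_j^2+C\int_\Omega|\nabla\chi_j|\le C4^jr^{d-1}v_j.
\]
The recursion $v_{j+1}\le(C4^jv_j)^{d/(d-1)}$ forces $v_j\to0$ if $v_0$ is small enough. This is the case for $R_0$ large, because $v_0\le C/R_0$. The open set $\Omega\cap B_r$ then has zero volume, so it is empty.
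\end{proof}

We call the ball $B(x,r)$ \emph{bad} if $N(\Omega,\lambda;B(x,4r))\ge1$. Otherwise we call it \emph{empty} or \emph{full}, according to the alternative in Lemma~\ref{lem:dichotomy}. The constant $C$ there does not depend on $R_0$. We take $R_0$ so large that $\Omega$ occupies at least half of every ball of radius at least $r/5$ contained in a full ball.

\begin{lemma}\label{lem:coarse}
Let $R\ge R_0$ and $r=R/\lambda<r_0$, and write $N=N(\Omega,\lambda)$. There is a compactly supported Lipschitz function $f:M\to[0,1]$ such that
\begin{gather}
\int|\nabla f|\le CNr^{d-1},\qquad|\{0<f<1\}|+|\Omega\cap\{f<1\}|\le CNr^d,\label{eq:coarse1}\\
|(B\cap\{f>0\})\setminus\Omega|\le CR^{-1}|B|\quad\text{for every ball $B$ of radius at least $r$}.\label{eq:coarse2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $r/10$-separated set, and let $\{\varphi_i\}$ be a partition of unity subordinate to the balls $B(x_i,r/5)$, with $|\nabla\varphi_i|\le C/r$. Let $f$ be the sum of those $\varphi_i$ for which $B(x_i,r)$ is full. The balls $B(x_i,4r)$ can be divided into $C$ disjoint families, so at most $CN$ of the balls $B(x_i,r)$ are bad, by \eqref{eq:super}.

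If $B(x_i,r)$ is full and $B(x_j,r)$ is empty, then $\varphi_i$ and $\varphi_j$ have disjoint supports, since otherwise $B(x_j,r/5)\subset B(x_i,r)\setminus\Omega$. Hence, outside the bad balls, $f$ takes only the values $0$ and $1$, and it equals $1$ on $\Omega$. This proves \eqref{eq:coarse1}. At most $C|B|r^{-d}$ full balls meet $B$, and each has volume at most $Cr^d/R$ outside $\Omega$. This proves \eqref{eq:coarse2}.
\end{proof}

In $\R^d$, take $R=R_0$. The Sobolev inequality bounds $|\{f=1\}|$ by $C(Nr^{d-1})^{d/(d-1)}$. Since $N\ge1$, it follows from \eqref{eq:coarse1} that
\begin{equation}\label{eq:global}
\lambda^{d-1}|\Omega|^{\frac{d-1}d}\le CN(\Omega,\lambda)\qquad\text{for all }\Omega\subset\R^d\text{ and }\lambda>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(1)]
Let $f_m^R$ be the function given by Lemma~\ref{lem:coarse} for $\Omega_m$, $\lambda_m$ and $R$. For fixed $R$, the sequence $(f_m^R)$ has bounded total variation, so it is precompact in $L^1(B)$ for every ball $B$. Moreover,
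\[
\limsup_{m\to\infty}\|f_m^R-\mathbf 1_{\Omega_m}\|_{L^1(B)}\le CR^{-1}|B|.
\]
As $R$ is arbitrary, $(\mathbf 1_{\Omega_m})$ is totally bounded in $L^1(B)$, and $\Omega_m\to E$ along a subsequence.

Now fix $R$ such that $CR^{-1}\le\frac12$ in \eqref{eq:coarse2}. By \eqref{eq:coarse1}, a further subsequence of $(f_m^R)$ converges to the indicator of a set $F\supset E$ of finite perimeter. By \eqref{eq:coarse2}, the set $F\setminus E$ has no point of density one. Hence $E=F$ up to a null set.
\end{proof}

In $\R^d$ we must also follow the volume that escapes to infinity. This is a standard concentration-compactness argument.

\begin{lemma}\label{lem:profiles}
Let $\Omega_m\subset\R^d$ have unit volume, let $\lambda_m\to\infty$, and suppose that $\lambda_m^{1-d}N(\Omega_m,\lambda_m)$ is bounded. Along a subsequence, there are finitely or countably many sets $E_i$ of finite perimeter and points $x_m^i$ such that
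\[
|x_m^i-x_m^j|\to\infty\ \ (i\ne j),\qquad\Omega_m-x_m^i\to E_i,\qquad\sum_i|E_i|=1.
\]
\end{lemma}

\begin{proof}
The functions $f_m=f_m^{R_0}$ are bounded in $W^{1,1}(\R^d)$, by \eqref{eq:coarse1} and the Sobolev inequality. Choose distinct $z_m^1,z_m^2,\dots\in\Z^d$ so that the numbers $v_m^j=|\{f_m=1\}\cap(z_m^j+Q)|$ are non-increasing in $j$ and add up to $|\{f_m=1\}|$. The Sobolev inequality on each unit cube shows that $\sum_j(v_m^j)^{(d-1)/d}$ is bounded. Hence, uniformly in $m$,
\[
v_m^J=O\bigl(J^{-\frac d{d-1}}\bigr),\qquad\sum_{j>J}v_m^j=O\bigl(J^{-\frac1{d-1}}\bigr).
\]
By \eqref{eq:coarse1}, the volume of $\Omega_m$ outside the first $J$ cubes is $O(J^{-1/(d-1)})+o(1)$.

Pass to a subsequence along which each difference $z_m^j-z_m^l$ either is bounded or tends to infinity. Boundedness of the difference is an equivalence relation, and we let $(x_m^i)$ run through one representative of each class. By Theorem~\ref{thm:gamma}(1) we may assume that $\Omega_m-x_m^i\to E_i$. The estimate above gives $\sum|E_i|\ge1$, and the reverse inequality holds because the points $x_m^i$ drift apart.
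\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{prop:surface}
Let $\lambda_m\to\infty$ and $\Omega_m\to E$, where $E$ has finite perimeter. For every open set $U\subset M$,
\[
\liminf_{m\to\infty}\lambda_m^{1-d}N(\Omega_m,\lambda_m;U)\ge\alpha_d\Per(E;U).
\]
\end{proposition}

\begin{proof}
We may assume that $\alpha_d>0$. Fix $0<a<a'<\alpha_d$ and a small $\eta>0$. By \eqref{def:alpha} and scaling, there is $\delta>0$ such that, for every cube $K=z+\ell Q$ with $z\in\partial H$,
\begin{equation}\label{eq:cubebound}
N(\Omega,\lambda;K)\ge a'(\lambda\ell)^{d-1}\quad\text{if }\lambda\ell\ge\delta^{-1}\text{ and }|(\Omega\triangle H)\cap K|\le\delta\ell^d.
\end{equation}
Fix finitely many disjoint cubes of this kind, with closures in the unit ball, that cover a part of $\partial H$ of area at least $(1-\eta)\omega_{d-1}$.

Let $x\in U$ belong to the reduced boundary of $E$. By De Giorgi's structure theorem, in suitable normal coordinates at $x$ we have, as $r\to0$,
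\[
r^{-1}E\to H,\qquad r^{1-d}\Per(E;\overline B(x,r))\to\omega_{d-1}.
\]
For $r$ small and then $m$ large, \eqref{eq:cubebound} therefore applies to $\Omega_m$ in each of the chosen cubes dilated by $r$. If $\eta$ is small enough in terms of $a'/a$, then \eqref{eq:super} and \eqref{eq:bilip} give
\[
\liminf_{m\to\infty}\lambda_m^{1-d}N(\Omega_m,\lambda_m;B(x,r))\ge a\Per(E;\overline B(x,r))
\]
for all sufficiently small $r$. By the Vitali--Besicovitch theorem, countably many disjoint balls of this type cover $U$ up to a $\Per(E;\cdot)$-null set. Sum over finite subfamilies using \eqref{eq:super}, and let $a\to\alpha_d$.
\end{proof}

Together with part (1), this proves Theorem~\ref{thm:gamma}(2). We now add the contribution of the boundary area that is invisible in the limit set.

\begin{proposition}\label{prop:bulk}
Let $M=\R^d$ with $d\ge3$. Suppose that $\lambda_m\to\infty$, that $\lambda_m^{1-d}N(\Omega_m,\lambda_m)$ is bounded, that $\Omega_m\to E$, and that the measures
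\begin{equation}\label{def:mum}
\mu_m=\lambda_m^{\frac{2-d}d}\de A_{\partial\Omega_m}
\end{equation}
converge vaguely to $\mu$. Then $\mu=\rho\de x$, where $\rho$ vanishes outside $E$, and for every open set $U$,
\begin{equation}\label{eq:bulk}
\liminf_{m\to\infty}\lambda_m^{1-d}N(\Omega_m,\lambda_m;U)\ge\alpha_d\Per(E;U)+\beta_d\int_U\rho^{d/2}.
\end{equation}
\end{proposition}

\begin{proof}
Note that $\lambda_m\de A_{\partial\Omega_m}=(\lambda_m^{d-1})^{2/d}\mu_m$. Lemma~\ref{lem:annuli} thus gives a constant $C_1$, independent of $\chi$ and $m$, such that
\begin{equation}\label{eq:tight}
\int\chi^2\de\mu_m\le C_1v_m^{\frac{d-2}d}+C_1\lambda_m^{-\frac{2(d-1)}d}\|\nabla\chi\|_\infty^2v_m,\qquad v_m=|\Omega_m\cap\{\chi>0\}|.
\end{equation}
It follows that $\mu(F)\le C_1|E\cap F|^{(d-2)/d}$ for every compact set $F$, which proves the first assertion.

Let $K$ be an open cube and let $\chi\in C_c^\infty(K)$ take values in $[0,1]$. By \eqref{eq:cutoff},
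\[
(1+2\eta)\int_K|\nabla u|^2-\lambda_m\int_{\partial\Omega_m}\chi^2u^2\ \ge\ q_{\Omega_m,\lambda_m}(\chi u)+\int_K\bigl(\eta|\nabla u|^2-C_{\eta,\chi}u^2\bigr).
\]
The index of the last form is finite and independent of $m$. By \eqref{eq:sub} and Lemma~\ref{lem:beta},
\[
N(\Omega_m,\lambda_m;K)\ge\beta_d\,\lambda_m^{d-1}\Bigl(\frac1{1+2\eta}\int\chi^2\de\mu_m\Bigr)^{d/2}|K|^{1-d/2}-O(1).
\]
Letting $m\to\infty$, and then $\eta\to0$ and $\chi\nearrow\mathbf 1_K$, we obtain
\[
\liminf_{m\to\infty}\lambda_m^{1-d}N(\Omega_m,\lambda_m;K)\ge\beta_d\,|K|\Bigl(\frac1{|K|}\int_K\rho\Bigr)^{d/2}.
\]
Sum over the dyadic cubes of a given generation that are contained in $U$. By the Lebesgue differentiation theorem and Fatou's lemma, the left-hand side of \eqref{eq:bulk} is at least $\beta_d\int_U\rho^{d/2}$. In particular, $\rho\in L^{d/2}$.

The finite measures $\Per(E;\cdot)$ and $\rho^{d/2}\de x$ are mutually singular. By inner regularity, there are disjoint open sets $U_1,U_2\subset U$ that carry, respectively, all but an arbitrarily small part of their masses in $U$. Apply Proposition~\ref{prop:surface} in $U_1$ and the last bound in $U_2$, and add the results using \eqref{eq:super}.
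\end{proof}

\subsection{Control via corrugation}\label{sec:corr}
The competitors in \eqref{def:alpha} may be very irregular near $\partial Q$, and only compactly supported functions are counted. In order to use them as tiles, we need to flatten them near $\partial Q$ and to count all functions.

\begin{proposition}\label{prop:cell}
For every $a>\alpha_d$ there are a cube $Z=z+LQ$ meeting $\partial H$ and a connected Lipschitz open set $G\supset H$, with $G\setminus H$ relatively compact in $Z$, such that
\[
n\bigl(G\cap Z,\de A_{\partial G\cap Z}\bigr)\le aL^{d-1}.
\]
\end{proposition}

\begin{proof}
We use four parameters, chosen in this order: $\eta$ small, $R_1$ large, $\eps$ small and $L$ large. By \eqref{def:alpha} and scaling, there are arbitrarily large $L$ and open sets $\Omega$, smooth near the closure of $Q_L=LQ$, such that
\begin{equation}\label{eq:competitor}
N(\Omega,1;Q_L)\le(\alpha_d+\eps)L^{d-1},\qquad|(\Omega\triangle H)\cap Q_L|\le\eps^2L^d.
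\end{equation}
Choose $R\in[R_1,2R_1]$ such that $L/R$ is an integer, and put
\[
T=\eps L,\qquad\Gamma=(-\tfrac L2+T,\tfrac L2-T)^{d-1}.
\]

\smallskip
\noindent\textbf{Step 1: Choice of two levels.}
By \eqref{eq:competitor} and the theorems of Fubini and Sard, there is $s\in(-2T,-T)$ such that $\{x_d=s\}$ is transverse to $\partial\Omega$ in $Q_L$ and
\begin{equation}\label{eq:bottom}
|(\Gamma\times\{s\})\setminus\Omega|\le2\eps L^{d-1}.
\end{equation}
Consider next the balls $B(z,R_0)$, with $z\in\Z^d\cap(\Gamma\times[T,2T])$, that meet $\Omega$. By Lemma~\ref{lem:dichotomy}, each of them is bad or full. By \eqref{eq:super} and \eqref{eq:competitor}, at most $CL^{d-1}$ are bad and at most $C\eps^2L^d$ are full. Hence, if $L\ge\eps^{-2}$, there is an integer $t\in[T,2T]$ such that at most $C\eps L^{d-1}$ of these balls are centred at height $t$.

\smallskip
\noindent\textbf{Step 2: Construction of the tile.}
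Let $U=\Gamma\times(s-R,t)$. Let $\mathcal S$ consist of the balls at height $t$ found in Step~1, together with the balls $B(z,R_0)$ for which $z\in\Z^d$ lies within distance $\sqrt d$ of $\partial\Gamma\times[s-R,t]$. Then $\#\mathcal S\le C\eps L^{d-1}$. The union $S$ of these balls is relatively compact in $Q_L$, and it contains every point of $\overline\Omega$ within distance $1$ of the top face or the lateral faces of $U$. Define
\[
G=\{x_d<s\}\cup(\Omega\cap U)\cup S.
\]
Since $\overline\Omega\cap\partial U\subset G$, near each of its boundary points $G$ is a union of some of the sets $\{x_d<s\}$, $\Omega$ and $B\in\mathcal S$. After a small generic increase of the radii, the boundaries of these sets are in general position, so $G$ is Lipschitz. Moreover,
\begin{equation}\label{eq:boundaryG}
\partial G\cap Q_L\subset\bigl(\partial\Omega\cap U\cap\{x_d\ge s\}\bigr)\cup\partial S\cup F,
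\end{equation}
where $F=(Q_L\cap\{x_d=s\})\setminus G$. By \eqref{eq:bottom}, $|F|\le C\eps L^{d-1}$.

\smallskip
\noindent\textbf{Step 3: Splitting the quadratic form.}
Let
\[
\chi(x)=\bigl(1-\dist(x,\Gamma\times(-\infty,t))\bigr)_+\,\min\Bigl\{1,\frac{(x_d-s+R)_+}R\Bigr\}.
\]
This function has compact support in $Q_L$ and equals $1$ on $U\cap\{x_d\ge s\}$. By Step~2, $\Omega\cap\supp\chi\subset G$, and
\[
|\nabla\chi|^2\le2\cdot\mathbf 1_S+2R^{-2}\mathbf 1_{\{s-R<x_d<s\}}\qquad\text{almost everywhere on }\Omega.
\]
Divide the slab $Q_L\cap\{s-R<x_d<s\}$ into $(L/R)^{d-1}$ cubes $K$ of side $R$. Let $C_0$ bound the overlap of the balls $B\in\mathcal S$, and put
\begin{align*}
q_B(u)&=\frac\eta{C_0}\int_B|\nabla u|^2-\int_{\partial B}u^2-\frac4\eta\int_Bu^2,\\
q_K(u)&=\eta\int_K|\nabla u|^2-\int_{F\cap\partial K}u^2-\frac4{\eta R^2}\int_Ku^2.
\end{align*}
All the sets $B$ and $K$ are contained in $G\cap Q_L$. By \eqref{eq:cutoff} and \eqref{eq:boundaryG},
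\begin{equation}\label{eq:split}
(1+3\eta)\int_{G\cap Q_L}|\nabla u|^2-\int_{\partial G\cap Q_L}u^2\ \ge\ q_{\Omega,1}(\chi u)+\sum_Bq_B(u)+\sum_Kq_K(u).
\end{equation}

\smallskip
\noindent\textbf{Step 4: Counting.}
We have $\ind q_B\le C_\eta$, and $\ind q_K\le C_{\eta,R_1}$ for every $K$. For most cubes we can do better. The trace operator maps $W^{1,2}(K)$ into $L^p(\partial K)$ for some $p>2$. Hence there is $\gamma=\gamma(\eta,R_1)>0$ such that
\[
\int_{F\cap\partial K}u^2\le\frac\eta2\int_K|\nabla u|^2+\frac1{R^2}\int_Ku^2\qquad\text{if }|F\cap\partial K|\le\gamma.
\]
For such a cube, rescaling to $Q$ shows that $\ind q_K\le C_\eta$, independently of $R_1$. There are at most $C\eps L^{d-1}/\gamma$ other cubes. By \eqref{eq:sub} and \eqref{eq:competitor}, the left-hand side of \eqref{eq:split} has index at most
\[
\bigl(\alpha_d+C_\eta R_1^{1-d}+C_{\eta,R_1}\eps\bigr)L^{d-1}\le(\alpha_d+\eta)L^{d-1},
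\]
given the order in which the parameters are chosen.

Discard the components of $G$ that do not contain $\{x_d<s\}$; this does not increase the index. Translate so that $s=0$, and contract by the factor $1+3\eta$. We obtain the required bound with $(\alpha_d+\eta)(1+3\eta)^{d-1}$ in place of $a$, and this is less than $a$ for small $\eta$.
\end{proof}

\begin{proposition}\label{prop:corrugation}
Let $E\subset M$ be a domain and $a>\alpha_d$. For all large $\lambda$ there are a tubular neighbourhood $W_\lambda$ of $\partial E$, of width $O(1/\lambda)$, and a Lipschitz open set $E_\lambda$ with $E\subset E_\lambda\subset E\cup W_\lambda$, such that
\begin{equation}\label{eq:collar}
N(E_\lambda,\lambda)\le n\bigl(E_\lambda\cap W_\lambda,\lambda\de A_{\partial E_\lambda}\bigr)\le a\,|\partial E|\,\lambda^{d-1}.
\end{equation}
If $E$ is connected, so is $E_\lambda$.
\end{proposition}

\begin{proof}
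Take $G$, $Z$ and $L$ from Proposition~\ref{prop:cell} for some $a'\in(\alpha_d,a)$, and let $\eta>0$ be small. Triangulate $\partial E$ finely. Fermi coordinates then give disjoint $(1+\eta)$-bi-Lipschitz charts $V_i\times(-\delta,\delta)\to M$, one over each open simplex of dimension $d-1$, in which $E$ corresponds to $H$.

Put $\tau=(1+\eta)^{2d+2}\lambda$. In each cube $\tau^{-1}(Z+z)$, $z\in L\Z^{d-1}\times\{0\}$, that is contained in one of these charts, replace $H$ by $\tau^{-1}(G+z)$. This defines $E_\lambda$. There are at most $(1+\eta)^{d-1}|\partial E|(\tau/L)^{d-1}$ such cubes. On the image $Z'$ of each, the form
\[
\frac1{1+\eta}\int_{E_\lambda\cap Z'}|\nabla u|^2-\lambda\int_{\partial E_\lambda\cap Z'}u^2
\]
has index at most $a'L^{d-1}$, by the choice of $\tau$.

Up to a null set, the rest of $\partial E_\lambda$ lies in $\partial E$, within distance $O(1/\lambda)$ of the $(d-2)$-skeleton. It is covered by the top faces of $O(\lambda^{d-2})$ Fermi coordinate cubes $K\subset E$ of side $1/\lambda$ with bounded overlap. We assign to them the remaining fraction $\eta/(1+\eta)$ of the Dirichlet energy. By scaling, each contributes a form whose index is bounded independently of $\lambda$.

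Only the energy in a neighbourhood $W_\lambda$ of width $O(1/\lambda)$ has been used. By \eqref{eq:sub}, the middle term of \eqref{eq:collar} is at most $(1+C\eta)a'|\partial E|\lambda^{d-1}+O(\lambda^{d-2})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(3)]
A set of finite volume and perimeter is the $L^1$ limit of domains whose boundary areas converge to its perimeter. To each of them apply Proposition~\ref{prop:corrugation} with $\lambda=\lambda_m+1$, and smooth the result so that its counting function at $\lambda_m$ obeys the same bound. Let $a\to\alpha_d$ and take a diagonal sequence. This bounds the upper limit, and part (2) bounds the lower limit.
\end{proof}

Applying Theorem~\ref{thm:gamma}(3) to a Euclidean ball and comparing with \eqref{eq:global}, we see that $\alpha_d>0$.

\subsection{Control via perforation}
The near-minimisers in \eqref{def:beta} can be realised by small holes. This is the homogenisation construction of \cite{GHL,GKL}. We need only one inequality, for a mixed problem, and we include its short proof.

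\begin{lemma}\label{lem:holes}
Let $d\ge3$, $0<\rho\in C^\infty(\overline Q)$, $\tau>0$ and $0<\eta<1$. There is a finite union $T\subset Q$ of disjoint closed balls, of arbitrarily small volume, such that
\[
\tau|\partial T|=(1-\eta)\int_Q\rho,\qquad n(Q\setminus T,\tau\de A_{\partial T})\le n(Q,\rho\de x).
\]
\end{lemma}

\begin{proof}
Divide $Q$ into cubes $Q_i$ of side $h$. Let $T$ be the union of the balls $B_i$ concentric with $Q_i$ and such that $\tau|\partial B_i|=(1-\eta)\int_{Q_i}\rho$. Their radii $r_i$ are of order $h^{d/(d-1)}=o(h)$, so $|T|\to0$ as $h\to0$.

Let $u_i$ be the mean of $u$ on $Q_i$. The trace inequality on $B_i$, H\"older's inequality and the Sobolev--Poincar\'e inequality on $Q_i$ give
\[
\int_{\partial B_i}|u-u_i|^2\le Cr_i\int_{B_i}|\nabla u|^2+Cr_i\|u-u_i\|^2_{L^{2d/(d-2)}(Q_i)}\le Cr_i\int_{Q_i}|\nabla u|^2.
\]
Together with Poincar\'e's inequality, this shows that, as $h\to0$,
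\begin{equation}\label{eq:norms}
\Bigl|\,\|u\|_{L^2(\tau\de A_{\partial T})}-\|u\|_{L^2((1-\eta)\rho\de x)}\Bigr|\le o(1)\,\|\nabla u\|_{L^2(Q)}.
\end{equation}

Suppose that the second assertion fails along a sequence $h\to0$. There are then $n(Q,\rho\de x)+1$ functions, orthonormal in $L^2(\tau\de A_{\partial T})$, on whose span $\int_{Q\setminus T}|\nabla u|^2\le\tau\int_{\partial T}u^2$. Extend them harmonically into $T$. This multiplies their energy by a bounded factor \cite{RT}, so by \eqref{eq:norms} they are bounded in $W^{1,2}(Q)$. Along a subsequence they have weak limits, which are orthonormal in $L^2((1-\eta)\rho\de x)$. Since $|T|\to0$, lower semicontinuity gives $\int_Q|\nabla u|^2\le(1-\eta)\int_Q\rho u^2$ on the span of the limits. This contradicts the definition of $n(Q,\rho\de x)$.
\end{proof}

\section{Eigenvalue bounds}\label{sec:bounds}

\subsection{Bounds via the isoperimetric inequality}

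\begin{proof}[Proof of \eqref{eq:volume} and \eqref{eq:twoterm}]
By \eqref{eq:global} and \eqref{eq:CEG}, $X_k$ and $Y_k$ are uniformly bounded, and $\CA\le2$. It therefore suffices to prove \eqref{eq:twoterm}, where for $d=2$ we omit the term $\beta_dy$. Indeed, if \eqref{eq:volume} failed, a subsequence of counterexamples would contradict this inequality.

Normalise $|\Omega_m|=1$ and put $\lambda_m=\sigma_{k_m}(\Omega_m)$. Since $x>0$, we have $\lambda_m\to\infty$, and
\[
\lambda_m^{1-d}N(\Omega_m,\lambda_m)\le\lambda_m^{1-d}k_m\to1/x.
\]
Let $E_i$ and $x_m^i$ be given by Lemma~\ref{lem:profiles}.

Suppose that $d\ge3$. The measures \eqref{def:mum} satisfy $\mu_m(\R^d)^{d/2}\to y/x$. By Proposition~\ref{prop:bulk}, we may assume that their translates by $-x_m^i$ converge vaguely to $\rho_i\de x$, where $\rho_i$ vanishes outside $E_i$. No mass is lost in the limit. To see this, apply \eqref{eq:tight} with a $1$-Lipschitz cut-off that vanishes on $\bigcup_{i\le J}B(x_m^i,\ell)$ and equals $1$ outside $\bigcup_{i\le J}B(x_m^i,\ell+1)$. Since $\sum|E_i|=1$, the quantity $\limsup v_m$ is arbitrarily small when $J$ and $\ell$ are large. Hence, by H\"older's inequality,
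\[
\frac yx=\Bigl(\sum_i\int_{E_i}\rho_i\Bigr)^{d/2}\le\sum_i\int_{E_i}\rho_i^{d/2}.
\]

For fixed $J$ and $\ell$, the balls $B(x_m^i,\ell)$, $i\le J$, are eventually disjoint. In each of them apply Proposition~\ref{prop:bulk}, or Proposition~\ref{prop:surface} if $d=2$. Letting $J,\ell\to\infty$, we obtain
\begin{equation}\label{eq:deficit}
\frac1x\ge\alpha_dP_d(1+D)+\beta_d\frac yx,\qquad\text{where}\quad1+D=\frac1{P_d}\sum_i\Per(E_i).
\end{equation}

It remains to show that $A^2\le CD$. Let $E_1$ be a set of largest volume $v$ among the $E_i$. The isoperimetric inequality gives
\[
1+D\ge\sum_i|E_i|^{\frac{d-1}d}\ge v^{-1/d}.
\]
Thus $D\ge0$ and $1-v\le dD$. We may assume that $D\le1$. Then
\[
\frac{\Per(E_1)}{P_d\,v^{(d-1)/d}}\le(1+D)^d\le1+CD.
\]
By the quantitative isoperimetric inequality \cite{FMP}, the left-hand side is at least $1+\CA(E_1)^2/C$. Hence there is a ball $B$ of unit volume with $|B\setminus E_1|\le C\sqrt D$, and
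\[
A\le\lim_{m\to\infty}2\,|B\setminus(\Omega_m-x_m^1)|=2\,|B\setminus E_1|\le C\sqrt D.
\]
Inserting this in \eqref{eq:deficit} proves \eqref{eq:twoterm}.
\end{proof}

\subsection{Saturated bounds via corrugation and perforation}

\begin{proof}[End of the proofs of Theorems \ref{thm:volume} and \ref{thm:twoterm}]
Let $x>0$ and $y\ge0$ satisfy the strict inequality $\alpha_dP_dx+\beta_dy<1$. For $d=2$ we take $y=0$ and omit the second term. We construct connected domains with
\begin{equation}\label{eq:goal}
\liminf X_k(\Omega_k)\ge x,\qquad\liminf Y_k(\Omega_k)\ge y.
\end{equation}

Let $E$ be a ball of unit volume and put $\lambda=(xk)^{1/(d-1)}$. Let $E_\lambda$ be given by Proposition~\ref{prop:corrugation}, with $a$ close to $\alpha_d$. If $y=0$, take $\Omega_k=E_\lambda$. Then $N(\Omega_k,\lambda)\le aP_dxk\le k$.

If $y>0$, choose $b>\beta_d$ and $\eta>0$ such that $aP_dx+(1-\eta)^{-d}by\le1$. Choose $\rho$ in \eqref{def:beta} such that $n(Q,\rho\de x)\le b\,m_0^{d/2}$, where $m_0=\int_Q\rho$. Define $\ell$ by
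\[
(1-\eta)^2\ell^{-2}m_0=(yk)^{2/d}.
\]
For $k$ large, $E\setminus W_\lambda$ contains $J$ disjoint cubes of side $\ell$, with $(1-\eta)\ell^{-d}\le J\le\ell^{-d}$. From each of them remove a scaled copy of the set $T$ of Lemma~\ref{lem:holes}, with $\tau=\lambda\ell$ and $|T|\le1/k$. Let $\Omega_k$ be what remains of $E_\lambda$. By \eqref{eq:sub} and \eqref{eq:collar},
\[
N(\Omega_k,\lambda)\le aP_d\lambda^{d-1}+\ell^{-d}b\,m_0^{d/2}=\bigl(aP_dx+(1-\eta)^{-d}by\bigr)k\le k,
\]
while
\[
\lambda|\partial\Omega_k|\ge J(1-\eta)\ell^{d-2}m_0\ge(yk)^{2/d}.
\]

In both cases $\sigma_k(\Omega_k)\ge\lambda$ and $|\Omega_k|\to1$. After smoothing, this gives \eqref{eq:goal}. A diagonal argument extends \eqref{eq:goal} to the case $\alpha_dP_dx+\beta_dy=1$. There, \eqref{eq:volume} and \eqref{eq:twoterm} force the convergence asserted in \eqref{eq:volumesharp} and in Theorem~\ref{thm:twoterm}.
\end{proof}

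\begin{proof}[Proof of Corollary \ref{coro:theta}]
The functional equals $k^{p+q}X_k^pY_k^q$. By Theorem~\ref{thm:twoterm}, a limit point $(x,y)$ of $(X_k,Y_k)$ either has $x=0$, and then $x^py^q=0$, or satisfies $\alpha_dP_dx+\beta_dy\le1$. On this triangle, $x^py^q$ attains its maximum only at the point
\[
\alpha_dP_d\,x=\frac p{p+q},\qquad\beta_d\,y=\frac q{p+q}.
\]
This point is reached, by the second part of Theorem~\ref{thm:twoterm}, and there \eqref{eq:twoterm} forces $A=0$.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Let $|\Omega_k|=v$, and suppose that $k\,\sigma_k(\Omega_k)^{1-d}\to\Lambda<\infty$ along a subsequence. By parts (1) and (2) of Theorem~\ref{thm:gamma}, a further subsequence converges to a set $E$ of volume $v$, and
\[
\Lambda\ge\alpha_d\Per(E)\ge\alpha_dI_M(v).
\]
This gives the upper bound. It also shows that $E$ is isoperimetric when $\Lambda=\alpha_dI_M(v)$.

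For the lower bound, choose a domain $E$ of volume $v$ with $|\partial E|$ close to $I_M(v)$. Let $a>\alpha_d$, and define $\lambda$ by $a|\partial E|\lambda^{d-1}=k$. The set $E_\lambda$ of Proposition~\ref{prop:corrugation} satisfies $\sigma_k(E_\lambda)\ge\lambda$. Fix a vector field that points into $E$ along $\partial E$. Its flow takes $E_\lambda$ into $E$ in time $O(1/\lambda)$, so at some intermediate time the image has volume exactly $v$. By \eqref{eq:bilip}, this changes $\sigma_k$ by a factor $1+o(1)$. The same correction applies after smoothing. Let $a\to\alpha_d$ and $|\partial E|\to I_M(v)$.
\end{proof}

\subsection{Oscillation of optimal boundaries in the plane}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
Recall that $P_2=2\sqrt\pi$.

\smallskip
\noindent\textbf{Step 1: Lower bound for $\alpha_2$.}
Let $\widehat\Omega$ be obtained by filling in the holes of $\Omega$. Then $\widehat\Omega\supset\Omega$ and $\partial\widehat\Omega\subset\partial\Omega$, so $N(\widehat\Omega,\lambda)\le N(\Omega,\lambda)$. Each component $G$ of $\widehat\Omega$ is simply connected, and hence satisfies the Hersch--Payne--Schiffer inequality $\sigma_j(G)|\partial G|\le2\pi j$ \cite{HPS}. Taking $j=N(G,\lambda)$ and summing over the components, we get
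\[
2\pi N(\Omega,\lambda)\ge\lambda|\partial\widehat\Omega|\ge\lambda P_2|\Omega|^{1/2}.
\]
By \eqref{eq:volumesharp}, $\alpha_2\ge\frac1{2\pi}$.

\smallskip
\noindent\textbf{Step 2: Upper bound for $\alpha_2$.}
Let $\phi$ be a primitive of $(1+z^k/6)^2$. Since $\operatorname{Re}\phi'>0$ on the closed unit disc, $\phi$ maps the disc conformally onto a domain $\Omega$, whose area is at least $\pi$. If $u$ is harmonic and $u\circ\phi=\sum a_je^{ijt}$ on the circle, then
\[
\int_\Omega|\nabla u|^2=2\pi\sum_{j\in\Z}|j||a_j|^2,\qquad\int_{\partial\Omega}|u|^2=2\pi\sum_{j\in\Z}\bigl|a_j+\tfrac16a_{j-k}\bigr|^2.
\]
Impose the $k$ complex linear conditions $a_{j-k}=-a_j$, $0\le j<k$. Fix such a $j$, put $b_l=a_{j+lk}$, and let $\Sigma=\sum_{l\ne0,-1}|b_l|^2$. This residue class contributes at least $k(|b_0|^2+\Sigma)$ to the first sum. Using $|b_0||b_l|\le\frac18|b_0|^2+2|b_l|^2$ for $l=1$ and $l=-2$, we bound its contribution to the second sum by
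\[
\frac{37}{36}\sum_l|b_l|^2+\frac13\operatorname{Re}\sum_lb_l\overline{b_{l-1}}\le\frac{65}{36}|b_0|^2+\frac{67}{36}\Sigma\le\frac{15}8\bigl(|b_0|^2+\Sigma\bigr).
\]
Hence $\sigma_k(\Omega)\ge\frac8{15}k$, and \eqref{eq:volume} gives $\alpha_2\le\frac{15}{16\pi}$.

\smallskip
\noindent\textbf{Step 3: The perimeters.}
Suppose that $|\Omega_k|=1$ and $|\partial\Omega_k|\to P_2$ along a subsequence. By the isoperimetric inequality, the largest component $G_k$ of $\widehat\Omega_k$ has area tending to $1$ and perimeter tending to $P_2$. By Bonnesen's inequality, its inradius tends to $r=\pi^{-1/2}$. The Schwarz lemma then provides conformal maps $\phi_k$ from the unit disc onto $G_k$ with $\liminf|\phi_k'(0)|\ge r$, while the mean of $|\phi_k'|$ on the circle tends to $r$. Parseval's identity for $\sqrt{\phi_k'}$ shows that $|\phi_k'|\to r$ in $L^1$ of the circle.

Fix a small $\eta>0$, and consider the trigonometric polynomials of degree at most $(1+\eta)k/2$, with the $L^2$ inner product. On this space the non-negative form $\int(r-|\phi_k'|)_+u^2$ has trace $o(k)$. Hence $\int|\phi_k'|u^2\ge(r-\eta)\int u^2$ on a subspace of codimension $o(k)$, whose dimension eventually exceeds $k$. Thus
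\[
\sigma_k(\Omega_k)\le\sigma_k(G_k)\le\frac{(1+\eta)k}{2(r-\eta)}.
\]
Along the subsequence, $\limsup\sigma_k(\Omega_k)/k\le\frac12\sqrt\pi<\frac8{15}\sqrt\pi$. By Step~2, $(\Omega_k)$ is not asymptotically maximising.
\end{proof}

\end{document}
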